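\documentclass[11pt, leqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Remark}[thm]{Remark}

\newcommand{\A}{{\bf A}}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[]{Complete families and the finiteness of quasi-affine moduli spaces of $K3$ type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{} An orthogonal modular variety is a quotient $X_T=\Omega_T/O^+(T)$. Here $T$ is a lattice of signature $(n,2)$, the domain $\Omega_T$ is a connected component of
$$
\{\omega\in {\bf P}(T\otimes\C)\ |\ \la\omega,\omega\ra=0,\ \la\omega,\bar\omega\ra<0\},
$$
and $O^+(T)$ is its stabilizer in $O(T)$. Up to finite covers and a change of sign in the form, the period spaces of Enriques surfaces, $K3$ surfaces and hyper-K\"ahler manifolds are of this kind. The moduli space of smooth polarized varieties is the complement of a discriminant, which consists of divisors $H_r=\Omega_T\cap r^\perp$ with $\la r,r\ra>0$.

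Borcherds [Bo] proved that for Enriques surfaces this complement is quasi-affine. Pappas [P] recovered the result by deducing from the Grothendieck-Riemann-Roch theorem that the Hodge bundle is torsion. Complete families of Enriques surfaces are therefore isotrivial, and the same holds for polarized $K3$ surfaces of degree $2$ ([BKPS]). We show here that, in dimension at least $5$, such an isotriviality theorem holds for only finitely many lattices. All the others have complete families, with about $n/2$ parameters.

To cover the various discriminants at once, fix an integer $B\geq 1$ and write $\pi_r$ for the orthogonal projection onto the line of $r$. For $r\in T\otimes\Q$ of positive norm, call $H_r$ a {\sl $B$-mirror} of $T$ if $B\cdot \pi_r(T)\subset T$. The $2$-mirrors are the mirrors of all the reflections in $O^+(T)$. If $T$ is integral, $r\in T$ and $\la r,r\ra$ divides $B$, then $H_r$ is a $B$-mirror. Let $X^0_T\subset X_T$ be the complement of the images of all $B$-mirrors. It depends only on the similarity class of $T$, that is, on $T$ up to isometry and positive rescaling of the form.

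\begin{thm}\label{main}
Fix $B\geq 1$. Apart from finitely many similarity classes, every lattice $T$ of signature $(n,2)$, with $n\geq 5$ arbitrary, has the following property. The variety $X_T$ contains a Shimura subvariety of dimension $\lfloor (n-3)/2\rfloor$ that meets no $B$-mirror, and $X_T^0$ contains a complete subvariety of dimension
$$
k(n)=\max\left(1,\left\lfloor (n-7)/2\right\rfloor\right).
$$
\end{thm}

There is no hypothesis on the level or on the discriminant group of $T$. We draw three consequences.

\begin{cor}\label{K3}
Apart from finitely many isometry classes, every primitive hyperbolic sublattice $S$ of rank $\rho\leq 15$ of the $K3$ lattice has the following property. There is a smooth family of $S$-polarized $K3$ surfaces over a complete variety of dimension $k(20-\rho)$, with finite period map, such that some class in $S$ is ample on every fiber.
\end{cor}

\begin{cor}\label{HK}
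Fix a deformation type of hyper-K\"ahler manifolds with $b_2\geq 8$. For all but finitely many degrees, every component of the moduli space of primitively polarized manifolds of that type and degree contains a complete subvariety of dimension $\max(1,\lfloor b_2/2\rfloor-5)$.
\end{cor}

\begin{cor}\label{GN}
Fix $B\geq 1$. There are only finitely many similarity classes of lattices $T$ of signature $(n,2)$, $n\geq 5$, for which $X^0_T$ is quasi-affine, or for which a meromorphic modular form of nonzero weight on a subgroup of finite index in $O^+(T)$ has its divisor supported on $B$-mirrors.
\end{cor}

Borcherds, Katzarkov, Pantev and Shepherd-Barron [BKPS] used Kummer surfaces to find a complete curve of polarized $K3$ surfaces of degree $28$. Debarre and Macr\`\i\ [DM] extended this to all degrees $2e$ with $e\geq 62$ and some smaller ones, and to various polarizations on manifolds of $K3^{[m]}$ and generalized Kummer type. For $B=2$, Corollary \ref{GN} contains the case $n\geq 5$ of the finiteness conjecture of Gritsenko and Nikulin [GN]. For forms that vanish only on mirrors of vectors of norm $2$, finiteness is due to Ma [Ma1] for $n\geq 7$ and to Wang [W1] for $n\geq 5$. For general reflections it was proved under additional hypotheses, such as a bound on the orders of vanishing, in [Ma2], [W2] and [LW]. These results exclude a modular form but do not produce a complete curve.

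Our proof uses neither Kummer surfaces nor Borcherds products. We average over the ways of placing a fixed Shimura variety in $X_T$, and Siegel's formula shows that one of them misses every mirror. This is modeled on the argument of Conway and Thompson for definite unimodular lattices without short vectors ([MH, Ch.~II, \S 9]). It settles lattices of squarefree level, and the rest follow by strong approximation. The passage to squarefree level goes back to Watson and is standard in the theory of hyperbolic reflection groups. Sublattices that represent no small numbers, as in Lemma \ref{local}, were used for hyper-K\"ahler manifolds by Amerik and Verbitsky [AV2].

\section{} Our reference for quadratic forms is [OM]. A lattice is a free $\Z$-module of finite rank with a nondegenerate symmetric bilinear form with values in $\Q$. The norm of $x$ is $\la x,x\ra$. We write $L^\vee$ for the dual of $L$, $L(a)$ for $L$ with the form multiplied by $a$, and $H$ for the even unimodular hyperbolic plane. A subscript $p$ denotes $p$-adic completion. Throughout, $B$ is fixed, $n\geq 5$, and
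$$
s=\lfloor (n+1)/2\rfloor\geq 3,\qquad m=n+2-s\geq s+1 .
$$
Notice that $s+1=\lceil (n+2)/2\rceil$.

Let $V=T\otimes \Q$, let $W\subset V$ be a subspace of signature $(s-2,2)$, and set $\Omega_W=\Omega_T\cap {\bf P}(W\otimes\C)$. The space $M=W^\perp$ is positive definite of dimension $m$. Denote the two projections by $\pi_W$ and $\pi_M$. If $H_r$ meets $\Omega_W$, then $\pi_W(r)$ is orthogonal to a negative definite plane in $W\otimes \R$ and so has norm $\geq 0$. Hence
\begin{equation}\label{meet}
H_r\cap\Omega_W\neq\emptyset\quad\Longrightarrow\quad \la \pi_M(r),\pi_M(r)\ra\leq \la r,r\ra .
\end{equation}
We call $T$ {\sl good} if there is such a $W$, anisotropic when $s\leq 4$, for which $\Omega_W$ meets no $B$-mirror of $T$. We will prove that all but finitely many similarity classes are good.

Call a lattice $L$ of signature $(n,2)$ {\sl reduced} if for every prime $p$
\begin{equation}\label{jordan}
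L_p=A\oplus A'(p),\qquad A,\ A'\ \hbox{unimodular},\qquad {\rm rank}\, A\geq {\rm rank}\, A' .
\end{equation}
Then ${\rm rank}\, A\geq s+1$, the lattice $L$ is integral, and the exponent $N$ of $L^\vee/L$ is squarefree.

\begin{lemma}\label{red}
After rescaling the form on $T$, there is a reduced lattice $L\subset T\otimes\Q$ such that:

(i) Every $B$-mirror of $T$ is a $B$-mirror of $L$.

(ii) For every $p$ there is an orthogonal decomposition $L_p=\bigoplus_{j\in\Z} L_{p,j}$ with $T_p=\bigoplus_j p^jL_{p,j}$.
\end{lemma}

\begin{proof}
Take Jordan splittings $T_p=\bigoplus_i J_i$, where $J_i^\vee=p^{-i}J_i$. Multiplying the form by $p$ shifts the indices $i$ by one at $p$ and does not change them at other primes. So we may assume that, for every $p$, the $J_i$ with $i$ even account for at least half of the rank. Set
$$
L=\sum_{a\in\Q^\times}\left(a^{-1}T\cap aT^\vee\right).
$$
Since $\min_{k\in\Z}\max(-k,k-i)=-\lfloor i/2\rfloor$, we have $L_p=\bigoplus_i p^{-\lfloor i/2\rfloor}J_i$. Thus $L$ is a reduced lattice, and (ii) holds with $L_{p,j}=p^{-j}(J_{2j}\oplus J_{2j+1})$. A self-adjoint operator that preserves $T$ also preserves $T^\vee$, and hence $L$. This applies to $B\pi_r$ and gives (i).
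\end{proof}

A {\sl $B$-vector} of a reduced lattice $L$ is a primitive $r\in L$ such that $H_r$ is a $B$-mirror of $L$. From $\pi_r(y)=\la y,r\ra r/\la r,r\ra$ and $NL^\vee\subset L$ we see that
\begin{equation}\label{norm}
\frac{B\cdot r}{\la r,r\ra}\in L^\vee\qquad\hbox{and}\qquad \la r,r\ra\ \hbox{divides}\ BN .
\end{equation}

Let $W_s$ be the $s$-dimensional quadratic space over $\Q$ with diagonal Gram matrix $(-1,-1,3,\ldots,3)$. For $s=3,4$ it is anisotropic, since it is so over $\Q_3$.

\begin{lemma}\label{local}
For each prime $p$ there is a power $c_p$ of $p$, independent of $n$, with the following property. For every reduced $L$ there is a subspace $Y\subset L\otimes\Q_p$ isometric to $W_s\otimes\Q_p$ such that:

(i) $c_p\pi_Y(L_p)\subset L_p$.

(ii) If $p\geq 5$, no vector of $L_p\cap Y$ has norm in $(\Z_p^\times)^2\cup p(\Z_p^\times)^2$.
\end{lemma}

\begin{proof}
A unimodular $\Z_p$-lattice of rank at least $5$ splits off $H$; for $p=2$ see [OM, 93:18]. Applying this repeatedly to the two summands in (\ref{jordan}), we obtain
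$$
L_p=L'\oplus P_1\oplus\cdots\oplus P_{s-3},
$$
where each $P_i$ is $H$ or $H(p)$, and $L'$ is integral of rank $7$ or $8$ with $pL'^\vee\subset L'$. Each $P_i$ contains a primitive vector $y_i$ of norm $3\cdot(2p)^2$. There are finitely many possibilities for $L'$ up to isometry. For each of them we fix a subspace $Y'\subset L'\otimes\Q_p$ isometric to $W_3\otimes\Q_p$; it exists because the codimension is at least $3$. Then $Y=Y'\oplus\bigoplus_i\Q_py_i$ satisfies (i), with $c_p$ depending only on $p$.

For $p\geq 5$ we choose $Y'$ as follows. The space $L'\otimes\Q_p$ is the orthogonal sum of two hyperbolic planes, with standard bases $e_1,f_1$ and $e_2,f_2$, and a space of dimension at least $3$. The latter represents all square classes with at most one exception. So it contains a vector $v$ of norm $u$ or $pu$, where $u$ is a nonsquare unit. The space $W_3\otimes\Q_p$ is isotropic, so it has a diagonalization $(\la v,v\ra,\alpha_1,\alpha_2)$. Let $Y'$ be spanned by
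$$
v,\qquad e_1+\tfrac12p^{2k}\alpha_1f_1,\qquad e_2+\tfrac12p^{2k}\alpha_2f_2 .
$$
It is isometric to $W_3\otimes\Q_p$, and as $k\to\infty$ it tends to the span $Y_\infty$ of $v,e_1,e_2$. Fix $k$ so large that $L'\cap Y'$ and $L'\cap Y_\infty$ have the same image in $L'/p^2L'$. The norm of any vector of $L_p\cap Y=(L'\cap Y')\oplus\bigoplus_i\Z_py_i$ is then congruent modulo $p^2$ to $x^2\la v,v\ra$ for some $x\in\Q_p$. If this norm has valuation $0$ or $1$, it lies in the square class of $u$ or $pu$. This proves (ii).
\end{proof}

We will use Siegel's formula [Si] in the following form. Let $\Lambda$ be a positive definite lattice of rank $m\geq 4$ and let $\tau>0$ be rational. Give $O(\Lambda\otimes\Q)\backslash O(\Lambda\otimes\A_f)$ its invariant probability measure. The mean over $h$ of the number of vectors of norm $\tau$ in $h\Lambda$ is
\begin{equation}\label{siegel}
\frac{\pi^{m/2}\,\tau^{m/2-1}}{\Gamma(m/2)\sqrt{\det\Lambda}}\ \prod_p\alpha_p(\tau).
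\end{equation}
Here $\alpha_p$ is the density on $\Q_p$ of the image of the Haar probability measure of $\Lambda_p$ under $x\mapsto\la x,x\ra$. (By the product formula, the statement is unchanged under rescaling, so $\Lambda$ need not be integral.) If $p$ is odd, $\Lambda_p$ is unimodular and $\tau\in\Z_p^\times$, counting points modulo $p$ gives $\alpha_p(\tau)\leq 1+p^{-2}$. In all cases
\begin{equation}\label{dens}
\alpha_p(\tau)\leq 8\,|\tau|_p^{-1}.
\end{equation}
Indeed, multiplication of $x$ by units shows that $\alpha_p$ is constant on $\tau(\Z_p^\times)^2$. This set has measure at least $|\tau|_p/8$, and $\alpha_p$ has total integral $1$.

\begin{prop}\label{reduced}
All but finitely many reduced lattices with $n\geq 5$ are good.
\end{prop}

\begin{proof}
Fix a prime $\ell\equiv 1 \bmod 24B$ and set $c=c_2c_3c_\ell$. By quadratic reciprocity, every prime that divides $6B$ is a square modulo $\ell$.

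Let $L$ be reduced. It is indefinite, and each $L_p$ has a unimodular summand of rank at least $4$. Hence $L$ is the only class in its genus ([OM, \S\S 102, 104]). By the Hasse-Minkowski theorem, $V=L\otimes\Q$ contains a subspace $W$ isometric to $W_s$. For $p\nmid 6\ell$, the summand $A$ in (\ref{jordan}) has rank greater than $s$, so it contains the unimodular lattice with diagonal Gram matrix $(-1,-1,3,\ldots,3)$ of size $s$. Use this, Lemma \ref{local} and Witt's theorem to move $L_p$ by an element of $O(V_p)$ at finitely many primes. This does not change the isometry class of $L$, and it allows us to assume:

(a) $L_p\cap W_p$ is unimodular for $p\nmid 6\ell$.

(b) $c\pi_W(L)\subset L$.

(c) No vector of $L_\ell\cap W_\ell$ has norm in $(\Z_\ell^\times)^2\cup \ell(\Z_\ell^\times)^2$.

\noindent Let $M=W^\perp$, and let $h\in O(M\otimes\A_f)$ act trivially on $W$. Then $hL$ is isometric to $L$ and also satisfies (a), (b), (c). We will find $h$ such that no $B$-mirror of $hL$ meets $\Omega_W$.

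First, {\sl $W$ contains no $B$-vector}. Suppose that $r$ is one, of norm $e$. For $p\nmid 6\ell$, property (a) gives $y\in L_p$ with $\la y,r\ra=1$, so $e$ divides $B$ in $\Z_p$ by (\ref{norm}). Also $e$ divides $BN$, so $\ell^2\nmid e$. Thus $e$ or $e/\ell$ is a product of primes dividing $6B$. This contradicts (c).

Next, for each positive divisor $d$ of $N$ that is prime to $6\ell B$, consider
$$
L^{(d)}=L\cap dL^\vee,\qquad \Lambda^{(d)}=\pi_M(L^{(d)}),
$$
both with the form $\la\ ,\ \ra/d$. The lattice $L^{(d)}$ is integral. It is preserved by $c\pi_M$, because this operator is self-adjoint and preserves $L$. Since $\la \pi_Mx,\pi_Mx\ra=\la x,\pi_Mx\ra$, all norms in $\Lambda^{(d)}$ lie in $c^{-1}\Z$.

Suppose that $r$ is a $B$-vector of norm $e$ and that $H_r$ meets $\Omega_W$. Let $d$ be the largest divisor of $e$ prime to $6\ell B$. By (\ref{norm}), $d$ divides $N$, $e/d\leq 6\ell B^2$, and $r\in L^{(d)}$. We have just seen that $\pi_M(r)\neq 0$. By (\ref{meet}), the norm of $\pi_M(r)$ in $\Lambda^{(d)}$ therefore belongs to the set
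$$
\Theta=\{\tau\in c^{-1}\Z\ |\ 0<\tau\leq 6\ell B^2\},
$$
which is finite and depends only on $B$. Replacing $L$ by $hL$ replaces $\Lambda^{(d)}$ by $h\Lambda^{(d)}$. So it is enough to find $h$ with $\nu(h)=0$, where $\nu(h)$ is the total number of vectors with norm in $\Theta$ in all the lattices $h\Lambda^{(d)}$.

We now bound $\det\Lambda^{(d)}=\det L^{(d)}/\det(L^{(d)}\cap W)$ one prime at a time. If $p\nmid 6\ell d$, its valuation is ${\rm rank}\, A'$, by (a); this is positive when $p\mid N$. If $p\mid d$, then $L^{(d)}_p\simeq A(p)\oplus A'$ and $L^{(d)}_p\cap W_p=p(L_p\cap W_p)$, so the valuation is ${\rm rank}\, A-s\geq 1$. If $p\mid 6\ell$, then $(L_p\cap W_p)^\vee=\pi_W(L_p^\vee)$, and multiplication by $pc_p$ sends this into $L_p\cap W_p$. So the determinant of $L_p\cap W_p$ divides $(pc_p)^s$. Altogether
\begin{equation}\label{det}
\det\Lambda^{(d)}\geq N\cdot(6\ell c)^{-s}.
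\end{equation}

Let $t$ be the number of prime factors of $N$. The lattice $\Lambda^{(d)}_p$ is unimodular for $p\nmid 6\ell N$. Hence, by (\ref{dens}), the product of local densities in (\ref{siegel}) for $\tau\in\Theta$ is at most $8^t$ times a constant depending only on $B$. There are at most $2^t$ values of $d$. Combining (\ref{siegel}) and (\ref{det}), we find a constant $C$, depending only on $B$, such that
$$
\int\nu(h)\,dh\ \leq\ \frac{C^n}{\Gamma(m/2)}\cdot\frac{16^t}{\sqrt N}\, .
$$
Since $m>n/2$, the first factor is bounded and tends to $0$ as $n\to\infty$. The second is $\prod_{p\mid N}16/\sqrt p$, which is bounded and tends to $0$ as $N\to\infty$. So the mean of $\nu$ is less than $1$ outside a finite set of pairs $(n,N)$, and then $\nu(h)=0$ for some $h$. Each pair $(n,N)$ accounts for only finitely many $L$, since $|\det L|\leq N^{n+2}$.
\end{proof}

By Lemma \ref{red}(i), $T$ is good whenever $L$ is. An exceptional $L$ can still arise from infinitely many $T$, and we turn to these.

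\begin{prop}\label{tower}
Fix a reduced lattice $L$. Up to homothety, all but finitely many lattices $T\subset V=L\otimes\Q$ that satisfy (i) and (ii) of Lemma \ref{red} are good.
\end{prop}

\begin{proof}
After a homothety we may assume that, for every $p$, the least $j$ with $L_{p,j}\neq 0$ is $0$. Then $T\subset L$. Suppose that there is an infinite sequence of distinct such lattices $T_i$, none of them good. Their indices in $L$ tend to infinity. For each $T_i$ and each $p$, at most $n+2$ of the $L_{p,j}$ are nonzero. So, after passing to a subsequence, there are primes $p_i$ such that two consecutive nonzero summands for $T_i$ at $p_i$ have indices that differ by $g_i\geq 1$, and one of the following holds:

{\sl Case 1:} $p_i\to\infty$.

{\sl Case 2:} $p_i=p$ is constant and $g_i\to\infty$.

\noindent Cutting at this gap gives an orthogonal decomposition $L_{p_i}=E_i\oplus E_i'$ into nonzero summands.

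We first show that the $B$-mirrors of $T_i$ concentrate near these summands. Drop the index $i$, and let $r\in L$ be a primitive vector such that $H_r$ is a $B$-mirror of $T$. We claim:
\begin{equation}\label{conc}
\hbox{one of the components of $r$ in $E\oplus E'$ lies in $p^{\,g-v_p(BN)}L_p$.}
\end{equation}
Say that $E$ consists of the $L_{p,j}$ below the gap. We may assume that both components $r_E$, $r_{E'}$ are nonzero. Let $p^a$ and $p^{a'}$ be the exact powers of $p$ that divide them, so $\min(a,a')=0$. If $y\in L_{p,j}\subset E$, then $B\pi_r(p^jy)\in T_p$, and the $E'$-component of a vector of $T_p$ lies in $p^{j+g}E'$. As $\la r,r\ra$ is an integer, we obtain
$$
B\la y,r_E\ra\, r_{E'}\in p^gE'\qquad\hbox{for all}\ y\in E .
$$
Since $NE^\vee\subset E$, some $y\in E$ has $v_p(\la y,r_E\ra)\leq a+v_p(N)$. Hence $a+a'\geq g-v_p(BN)$, which proves (\ref{conc}). The claim is symmetric in $E$ and $E'$. From now on we name them so that ${\rm rank}\, E_i\geq {\rm rank}\, E_i'$; then ${\rm rank}\, E_i>s$.

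Call a subspace $W\subset V$ of signature $(s-2,2)$ {\sl admissible} if it contains no $B$-vector of $L$ and is anisotropic when $s\leq 4$. For any prime $p$, the admissible subspaces are dense in the Grassmannian of $s$-dimensional subspaces of $V_p$. To see this, choose distinct primes $\ell,q\neq p$ with $\ell\equiv 1\bmod 24BN$, and impose the following conditions on $W$:
\begin{itemize}
\item at the real place, the required signature;
\item at $q$, anisotropy if $s\leq 4$;
\item at $\ell$, that no vector of $L_\ell\cap W_\ell$ has norm in $(\Z_\ell^\times)^2$.
\end{itemize}
These conditions are open. They can be satisfied at $q$ because $m\geq 3$, and at $\ell$ by Lemma \ref{local}. The last one excludes $B$-vectors, by (\ref{norm}). Weak approximation for the Grassmannian now gives the density.

For an admissible $W$, with $M=W^\perp$, let $\Sigma$ be the finite set of nonzero vectors of $\pi_M(L)$ of norm at most $BN$. By (\ref{meet}) and (\ref{norm}),
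\begin{equation}\label{sigma}
\pi_M(r)\in\Sigma\quad\hbox{for every $B$-vector $r$ of $L$ with $H_r\cap\Omega_W\neq\emptyset$.}
\end{equation}
We are free to replace $T_i$, $E_i$, $E_i'$ by their images under an element of $O(L)$. We will do this so that (\ref{conc}) and (\ref{sigma}) become incompatible. Then $T_i$ is good, which is the contradiction we want. Let $G_p$ be the intersection of $O(L_p)$ with the image of ${\rm Spin}(V_p)$. It is an open subgroup of $SO(V_p)$. By strong approximation ([OM, 104:4]), each of its elements is a $p$-adic limit of elements of $O(L)$.

\medskip
{\sl Case 1.} Fix an admissible $W$. Take $p=p_i$ so large that $p\nmid 2BN$, the lattice $L_p\cap W_p$ is unimodular, and all vectors of $\Sigma$ have norm in $\Z_p^\times$. Reduction modulo $p$ gives an orthogonal decomposition $\bar L=\bar W\oplus\bar M$. Write $O'$ for the kernel of the spinor norm on the special orthogonal group. Every element of $O'(\bar L)$ lifts to $G_p$, and hence to $O(L)$.

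The space $\bar E_i$ is nondegenerate of dimension greater than $s$, so it contains a subspace isometric to $\bar W$. By Witt's theorem, an element of $O(\bar L)$ moves $\bar E_i$ to a subspace containing $\bar W$. Composing with an element of $O(\bar M)$, we can take it in $O'(\bar L)$. So we may assume
$$
\bar E_i=\bar W\oplus F,\qquad \bar M=F\oplus \bar E_i',\qquad F\neq 0,\quad \bar E_i'\neq 0 .
$$
The group $O'(\bar M)$ is transitive on the vectors of any given nonzero norm. There are at least $p^{m-1}/2$ of these, and at most $4p^{m-2}$ of them lie in $F\cup\bar E_i'$. Once $p>8\cdot\#\Sigma$, we can therefore apply an element of $O'(\bar M)$ and arrange that no vector of $\Sigma$ reduces into $F\cup \bar E_i'$. If $r\in L$ and $\pi_M(r)\in\Sigma$, both components of $r$ in $E_i\oplus E_i'$ are now nonzero modulo $p$. Since $g_i\geq 1$ and $v_p(BN)=0$, such an $r$ does not satisfy (\ref{conc}).

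\medskip
{\sl Case 2.} The projections onto the $E_i$ are self-adjoint idempotents in the compact ring ${\rm End}(L_p)$. After passing to a subsequence they converge, and the limit gives an orthogonal decomposition $L_p=E\oplus E'$ with ${\rm rank}\, E>s$ and $E'\neq 0$. Choose a nondegenerate subspace of $E\otimes\Q_p$ of dimension $s$. Its $G_p$-orbit is open in the Grassmannian, so it contains $W_p$ for an admissible $W$. Thus there is $\sigma\in G_p$ with
$$
\sigma E\otimes\Q_p=W_p\oplus F,\qquad M_p=F\oplus (\sigma E'\otimes\Q_p),\qquad F\neq 0 .
$$
The group $SO(M)$ is connected and acts irreducibly on $M_p$, and $G_p\cap SO(M_p)$ is Zariski dense in it. Multiplying $\sigma$ by an element of this subgroup, we may assume that no vector of $\Sigma$ lies in $F$ or in $\sigma E'\otimes\Q_p$.

Every $r$ in the compact set $K=\{r\in L_p\ |\ \pi_M(r)\in\Sigma\}$ now has two nonzero components in $\sigma E\oplus\sigma E'$. By compactness there is an integer $w$ such that neither component of any $r\in K$ lies in $p^wL_p$. Choose $\gamma\in O(L)$ congruent to $\sigma$ modulo $p^w$. For large $i$, the projections onto $\gamma E_i$ and onto $\sigma E$ are congruent modulo $p^w$. So neither component of any $r\in K$ in $\gamma E_i\oplus\gamma E_i'$ lies in $p^wL_p$. As soon as $g_i\geq w+v_p(BN)$ also holds, no $r\in K$ satisfies (\ref{conc}) for $\gamma T_i$.
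\end{proof}

We can now prove Theorem \ref{main}. By Lemma \ref{red} and the two propositions, all but finitely many similarity classes are good. Let $T$ be good and let $W$ be a subspace as in the definition. The stabilizer of $W$ in $O^+(T)$ acts on $\Omega_W$ through an arithmetic group. The quotient $X_W$ is a variety of dimension $s-2=\lfloor (n-3)/2\rfloor$. It has a finite morphism to $X_T$, whose image lies in $X_T^0$. If $s\leq 4$, then $X_W$ is complete because $W$ is anisotropic. If $s\geq 5$, the boundary of $X_W$ in its Baily-Borel compactification [BB] has dimension at most $1$. Two general hyperplane sections then cut out a complete subvariety of $X_W$ of dimension $s-4=k(n)$. \qed

\section{} It remains to deduce the corollaries. Corollary \ref{GN} is immediate. A quasi-affine variety contains no complete curve. A modular form as in the statement trivializes a nonzero power of the automorphic line bundle on a finite cover of $X^0_T$. This bundle is ample ([BB]), so again $X_T^0$ contains no complete curve.

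\begin{proof}[Proof of Corollary \ref{K3}]
Let $\Lambda$ be the $K3$ lattice and $T=S^\perp(-1)$, so that $n=20-\rho\geq 5$. Apply Theorem \ref{main} with $B=2$. In each exceptional similarity class, only finitely many integral lattices contain a vector of norm $2$. For the others there is no root to avoid, and the Baily-Borel compactification of $X_T$ itself provides complete subvarieties of dimension $n-2$. Each $T$ determines $S$ up to finitely many isometry classes. So, with finitely many exceptions, $X_T$ contains a complete subvariety $Z$ of dimension $k(n)$ whose periods are orthogonal to no $(-2)$-vector of $S^\perp$.

Let $\delta\in\Lambda$ be a $(-2)$-vector orthogonal to one of these periods. Its projection $\delta_S\in S^\vee$ is nonzero, and $\la\delta_S,\delta_S\ra\geq -2$ as in (\ref{meet}). The hyperplanes orthogonal to nonzero vectors of $S^\vee$ of norm at least $-2$ are locally finite in the positive cone of $S$. Choose a primitive $h\in S$ in this cone that lies on none of them. Then no $(-2)$-vector of $\Lambda$ is orthogonal to both $h$ and a period in $Z$. By the Torelli theorem and the surjectivity of the period map ([Hu, Ch.~6, 7]), a finite cover of $Z$ has a finite morphism to the fine moduli space of $K3$ surfaces with ample class $h$ and level $3$ structure. We can take this cover so that its monodromy acts trivially on $S$. The pull-back of the universal family is the family we want.
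\end{proof}

\begin{proof}[Proof of Corollary \ref{HK}]
Let $\Lambda$ be the Beauville-Bogomolov lattice of the deformation type, let $h\in\Lambda$ be the class of the polarization, and set $T=h^\perp(-1)$. Here $n=b_2-3\geq 5$. We use three known results.
\begin{itemize}
\item The period map identifies each component of the moduli space with a Zariski open subset of $\Omega_T/\Gamma$, where $\Gamma$ has finite index in $O^+(T)$ ([V], [Mk, Theorem 8.4]).
\item The complement of this subset is contained in the union of the divisors $H_\delta$, where $\delta\in T$ is a primitive MBM class. This follows from the description of the K\"ahler chambers in [AV1]; see also [So].
\item The norms of primitive MBM classes are bounded in terms of the deformation type ([AV3]).
\end{itemize}
Take for $B$ a common multiple of these norms. It is then enough to show that $T$ lies in a given similarity class for only finitely many values of $\la h,h\ra$.

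We have $|\det T|\geq \la h,h\ra/|\det\Lambda|$. If an integer $a$ divides all inner products on $T$, then $a^{b_2-2}$ divides $\det\Lambda$, as one sees by extending a basis of $T$ to a basis of $\Lambda$. So the determinant of the primitive integral rescaling of $T$ tends to infinity with $\la h,h\ra$.
\end{proof}

\begin{Remark}
{\rm
(a) The dimension of $W$ cannot be increased by more than $2$. If $T$ is even unimodular and $\dim W\geq n/2+3$, then $T\cap W$ splits off $H$ by [N, Corollary 1.13.5]. It therefore contains a vector of norm $2$, whose mirror meets $\Omega_W$.

(b) Some lower bound on $n$ is needed. For $T=H\oplus H(N)$ the surface $X_T$ is affine for every $N$. Our argument does not cover $n=3,4$, where the summand $A$ in (\ref{jordan}) can have rank $3$.

(c) The families of Corollary \ref{K3} spread out over a finitely generated ring, and their Hodge bundles remain ample over a dense open subset of its spectrum. So for each such $S$ there are complete non-isotrivial families in all but finitely many positive characteristics.
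}
\end{Remark}

\begin{thebibliography}{BKPS}

\bibitem[AV1]{AV1} E. Amerik, M. Verbitsky, {\it Rational curves on hyperk\"ahler manifolds}. Int. Math. Res. Not. (2015).

\bibitem[AV2]{AV2} E. Amerik, M. Verbitsky, {\it Construction of automorphisms of hyperk\"ahler manifolds}. Compos. Math. 153 (2017).

\bibitem[AV3]{AV3} E. Amerik, M. Verbitsky, {\it Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler geometry}. Int. Math. Res. Not. (2020).

\bibitem[BB]{BB} W. Baily, A. Borel, {\it Compactification of arithmetic quotients of bounded symmetric domains}. Ann. of Math. 84 (1966).

\bibitem[Bo]{Bo} R. Borcherds, {\it The moduli space of Enriques surfaces and the fake monster Lie superalgebra}. Topology 35 (1996).

\bibitem[BKPS]{BKPS} R. Borcherds, L. Katzarkov, T. Pantev, N. Shepherd-Barron, {\it Families of $K3$ surfaces}. J. Algebraic Geom. 7 (1998).

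\bibitem[DM]{DM} O. Debarre, E. Macr\`\i, {\it Complete curves in the moduli space of polarized $K3$ surfaces and hyper-K\"ahler manifolds}. arXiv:2108.00429.

\bibitem[GN]{GN} V. Gritsenko, V. Nikulin, {\it Automorphic forms and Lorentzian Kac-Moody algebras I, II}. Internat. J. Math. 9 (1998).

\bibitem[Hu]{Hu} D. Huybrechts, {\it Lectures on $K3$ surfaces}. Cambridge University Press, 2016.

\bibitem[LW]{LW} J. Li, H. Wang, {\it Finiteness of strongly reflective modular forms}. arXiv:2611.16819.

\bibitem[Ma1]{Ma1} S. Ma, {\it Finiteness of $2$-reflective lattices of signature $(2,n)$}. Amer. J. Math. 139 (2017).

\bibitem[Ma2]{Ma2} S. Ma, {\it On the Kodaira dimension of orthogonal modular varieties}. Invent. Math. 212 (2018).

\bibitem[Mk]{Mk} E. Markman, {\it A survey of Torelli and monodromy results for holomorphic-symplectic varieties}. In: Complex and differential geometry, Springer, 2011.

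\bibitem[MH]{MH} J. Milnor, D. Husemoller, {\it Symmetric bilinear forms}. Springer, 1973.

\bibitem[N]{N} V. Nikulin, {\it Integral symmetric bilinear forms and some of their applications}. Math. USSR Izv. 14 (1980).

\bibitem[OM]{OM} O. T. O'Meara, {\it Introduction to quadratic forms}. Springer, 1963.

\bibitem[P]{P} G. Pappas, {\it Grothendieck-Riemann-Roch and the moduli of Enriques surfaces}. Math. Res. Lett. 15 (2008).

\bibitem[Si]{Si} C. L. Siegel, {\it \"Uber die analytische Theorie der quadratischen Formen}. Ann. of Math. 36 (1935).

\bibitem[So]{So} J. Song, {\it On the image of the period map for polarized hyperk\"ahler manifolds}. arXiv:2101.04791.

\bibitem[V]{V} M. Verbitsky, {\it Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}. Duke Math. J. 162 (2013).

\bibitem[W1]{W1} H. Wang, {\it $2$-reflective lattices of signature $(n,2)$ with $n\geq 8$}. arXiv:2301.11536.

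\bibitem[W2]{W2} H. Wang, {\it On the classification of reflective modular forms}. arXiv:2301.12606.

\end{thebibliography}

\end{document}
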